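\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}
\def\B{\mathbb B}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\M{\mathcal M}\def\T{\mathcal T}\def\HH{\mathscr H}\def\LL{\mathscr L}
\def\g{\gamma}\def\d{\delta}\def\e{\varepsilon}
\def\BB{\mathrm{BB}}\def\tor{\mathrm{tor}}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\PU}{PU}\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title[A converse to the Deligne-Mostow theorem]
{Ball quotient models of moduli spaces of curves: a converse to the Deligne-Mostow theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

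\begin{abstract}
For finitely many weights, Deligne and Mostow identified the moduli space of weighted points on $\P^1$ with the complement of a hyperplane arrangement in a ball quotient. We prove a converse, for all genera and all finite covers. The moduli orbifold of curves of genus $g$ with $n$ unordered marked points has a finite \'etale cover which is such a complement if and only if $g=0$ and $n\le12$, or $g=1$ and $n\le3$, or $g=2$ and $n\le1$. For $g=0$ and $n\ge5$, the period map is necessarily one of those of Deligne and Mostow. We assume neither that the lattice is arithmetic nor that the hyperplanes are mirrors. In particular, the largest possible dimension is $9$, and it is attained only by the ancestral Eisenstein period map. As an application, the moduli space of $n$ ordered points is an arrangement complement only for $n\le8$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
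\subsection{Ball quotient models of $\M_{g,n}$}
The moduli space $\M_{g,n}$ of smooth $n$-pointed curves of genus $g$ is uniformized by the Teichm\"uller space $\T=\T_{g,n}$, of dimension $N=3g-3+n\ge1$. For $N\ge2$ this domain is not symmetric. Nevertheless, for a few values of $(g,n)$, a period map identifies the moduli space with an open subset of a ball quotient. Automorphic forms and the Baily-Borel and toroidal compactifications then become available, so one would like to know exactly when this happens.

Let $\Mod=\Mod_{g,n}$ be the mapping class group, allowed to permute the marked points, and let $\PMod$ be its pure subgroup. An \emph{arrangement} for a lattice $\Gamma\subset\PU(1,N)$ is a locally finite union $\HH\subset\B^N$ of finitely many $\Gamma$-orbits of complex hyperplanes, each of finite volume modulo its stabilizer. A \emph{ball model} of type $(g,n)$ is an isomorphism of algebraic orbifolds
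\begin{equation}\label{eq:model}
\T/H\cong(\B^N\setminus\HH)/\Gamma,
\end{equation}
where $H\subset\Mod$ is any subgroup of finite index. The spaces $\T/H$ include the moduli spaces with level structure and, for $g=0$, the components of Hurwitz spaces of covers of $\P^1$, taken modulo $\PGL_2(\C)$. The isomorphism (\ref{eq:model}) lifts to a covering map $f:\T\to\B^N\setminus\HH$, which we call the \emph{period map}. Two period maps are \emph{equivalent} if they differ by an automorphism of $\B^N$.

The classical examples have genus $0$. To weights $\mu=(\mu_1,\dots,\mu_n)$ with $0<\mu_i<1$ and $\sum\mu_i=2$ one attaches the map $f_\mu:\T_{0,n}\to\B^{n-3}$ given by the periods of $\prod(x-x_i)^{-\mu_i}dx$. We say that $\mu$ satisfies $\Sigma$INT if, whenever $i\ne j$ and $\mu_i+\mu_j<1$,
\begin{equation}\label{eq:int}
k_{ij}:=\frac{2}{1-\mu_i-\mu_j}\ \text{ is an integer, and is even unless }\mu_i=\mu_j.
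\end{equation}

\begin{thm}[{\cite{DM86,Mos86}, \cite[Theorem 0.2]{Thu98}}]\label{thm:DM}
Let $n\ge5$ and let $\mu$ satisfy $\Sigma\mathrm{INT}$. Then $f_\mu$ is the period map of a ball model, where $H=H_\mu$ is the group of mapping classes preserving $\mu$.
\end{thm}

The largest of these is the ancestral Eisenstein case $\mu=(\frac16)^{12}$. The failure of $\Sigma$INT, however, only excludes the particular map $f_\mu$. Hulek, Kond\=o and Maeda asked whether some other period map might give a ball quotient model for $12$ ordered points \cite[Question 2.3]{HKM24}. The same issue arises for every $(g,n)$ and every $H$.

\begin{que}\label{que:main}
For which $(g,n)$ does a ball model exist? Are there period maps other than the hypergeometric ones?
\end{que}

\subsection{Main results}
Our first theorem answers the first part of Question \ref{que:main}.

\begin{thm}[{Proposition \ref{prop:exist}, Theorems \ref{thm:zero}, \ref{thm:positive}}]\label{main:list}
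A ball model of type $(g,n)$ exists if and only if one of the following holds:
\[
g=0,\ 4\le n\le12;\qquad g=1,\ 1\le n\le3;\qquad g=2,\ n\le1.
\]
\end{thm}

We also determine the period maps. The types $(1,2)$ and $(2,0)$ reduce to genus $0$, because $\T_{1,2}\cong\T_{0,5}$ and $\T_{2,0}\cong\T_{0,6}$.

\begin{thm}[{Theorem \ref{thm:zero}, Proposition \ref{prop:sporadic}}]\label{main:maps}
The following holds.
\begin{enumerate}
\item Every period map of type $(0,n)$, $n\ge5$, is equivalent to $f_\mu$ for some $\mu$ satisfying $\Sigma\mathrm{INT}$, and $H\subset H_\mu$.
\item Up to equivalence, there is exactly one period map of type $(2,1)$, and there are at most five of type $(1,3)$.
\end{enumerate}
\end{thm}

Thus the Deligne-Mostow list cannot be enlarged by passing to Hurwitz spaces, even if one allows different orbifold orders on different divisors over the same collision locus. This gives a characterization of the ancestral Eisenstein case which does not mention hypergeometric functions.

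\begin{cor}\label{cor:nine}
Every ball model has dimension $N\le9$. If $N=9$, then $(g,n)=(0,12)$ and the period map is equivalent to $f_\mu$ with $\mu=(\frac16)^{12}$. If $N\ge4$, then $\Gamma$ is arithmetic.
\end{cor}

The next statement rules out the isomorphism of open varieties asked for in the second part of \cite[Question 2.3]{HKM24}.

\begin{cor}\label{cor:ordered}
Let $n\ge5$. There is an isomorphism of varieties $\M_{0,n}\cong(\B^{n-3}\setminus\HH)/\Gamma$, for some lattice $\Gamma$ and some arrangement $\HH$ containing the mirrors of all reflections in $\Gamma$, if and only if $n\le8$.
\end{cor}

For the proofs, we attach \emph{exponents} to the simple closed curves on the surface. They measure the cone angles of the period map along the boundary divisors. The residue theorem gives linear relations among them, but on a cover these relations hold only on average. The main step is the following theorem, which turns them into pointwise relations. The average $\langle\,\cdot\,\rangle$ is defined in (\ref{eq:mean}).

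\begin{thm}[{Section \ref{sec:five}}]\label{main:five}
Let $\varphi$ be a complex-valued function on the set of curves of the five-punctured sphere, invariant under a subgroup of finite index of $\PMod_{0,5}$. For a curve $\g$, let $W_\g$ be the four-holed sphere that it bounds. Assume that
\[
\langle\varphi\rangle_{W_\g}=-2\varphi(\g)\quad\text{for all }\g.
\]
Then there are $x_1,\dots,x_5$ with $\sum x_i=0$ such that $\varphi(\g)=x_i+x_j$ whenever $\g$ surrounds the punctures $i$ and $j$.
\end{thm}

\subsection{Relation to previous work}
Hypergeometric functions have been characterized by their local behavior by Terada \cite{Ter73} and by Deligne and Mostow \cite{DM93}. Couwenberg, Heckman and Looijenga showed that connections of Dunkl type on the braid arrangement are essentially Lauricella connections \cite[Subsection 2.6]{CHL05}. These results concern $\M_{0,n}$ itself, whose boundary divisors are indexed by subsets of the marked points. Here the cover is arbitrary, and the monodromy around its boundary divisors may be trivial.

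Nakano and Matsukawa \cite{NM26} proved that no weighted GIT quotient of $n\ge9$ ordered points is the Baily-Borel compactification of an arithmetic ball quotient. This answers the first part of \cite[Question 2.3]{HKM24}. They fix the compactification and allow any branch divisor, whereas Corollary \ref{cor:ordered} fixes the open part and allows any compactification and any lattice. Neither statement implies the other.

The existence part of Theorem \ref{main:list} is not new. In positive genus, examples of the types $(1,2)$, $(1,3)$ and $(2,1)$ appear in the work of Livn\'e \cite{Liv81} and of Deroin and March\'e \cite{DeM22}. Hurwitz spaces which are ball quotients were studied by Doran \cite{Dor04} and Looijenga \cite{Loo24}. Kond\=o's ball quotients for genus $3$ and $4$ \cite{Kon00,Kon02} are not ball models in our sense, since one has to remove or modify loci in the interior of $\M_g$. Theorem \ref{main:list} shows that such a modification is unavoidable. We prove nothing about models of that more general kind.

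Our use of connections with logarithmic poles follows \cite{CHL05}. The formula in Proposition \ref{prop:residue} is a version of the relative proportionality of Hirzebruch and H\"ofer \cite{BHH87}. Cycles with coefficients in a local system, used in Section \ref{sec:five}, are familiar from the work of Funke and Millson \cite{FuM06}.

\subsection{Basic concepts used in the present paper}
Let $S$ be a surface of genus $g$ with $n$ punctures. A \emph{curve} is an isotopy class of essential, non-peripheral simple closed curves, and a \emph{multicurve} is a set of distinct disjoint curves. A \emph{hole} of a subsurface is a puncture or a boundary component. We write $T_\g$ for the Dehn twist about $\g$. If $\g$ surrounds exactly two punctures, we write $\tau_\g$ for the half twist, so that $\tau_\g^2=T_\g$. For standard facts on curves and mapping classes we refer to \cite{FM12}.

Let $W$ be a four-holed sphere, and let $\varphi$ be a function on the curves in $W$ which is invariant under a subgroup of finite index $d$ of $\PMod_{0,4}$. This subgroup defines a cover $C\to\overline\M_{0,4}$ of degree $d$. The cusps $p$ of $C$ correspond to the orbits of curves. If $e_p$ denotes the ramification index at $p$, we put
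\begin{equation}\label{eq:mean}
\langle\varphi\rangle_W:=\frac1d\sum_pe_p\,\varphi(p).
\end{equation}
This does not depend on the subgroup, and $\langle1\rangle_W=3$.

A \emph{flat} of $\HH$ is a non-empty intersection of hyperplanes of $\HH$ in $\B^N$. The hyperplanes themselves are the flats of codimension $1$.

\subsection{Organization of the paper}
In Section \ref{sec:prelim} we recall the examples and show that a ball model gives a logarithmic projective connection. In Section \ref{sec:exp} we define the exponents and prove the averaged relations. Section \ref{sec:five} contains the proof of Theorem \ref{main:five}. In Section \ref{sec:proof} we recover the weights from the exponents and deduce the remaining results.

\subsection{Notation and diagram}
The following spaces are introduced in Section \ref{sec:prelim}.
\begin{itemize}
\item $X$ is the normalization of $\overline\M_{g,n}/S_n$ in $\T/H$.
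\item $\overline{\B^N/\Gamma}^{\BB}$ and $\overline{\B^N/\Gamma}^{\tor}$ are the Baily-Borel and toroidal compactifications. For non-arithmetic $\Gamma$, see \cite{Mok12}.
\item $Y$ is the blow-up of $\overline{\B^N/\Gamma}^{\tor}$ along the flats of $\HH$.
\end{itemize}
They are related by birational morphisms:
\[
\begin{CD}
Y@>>>\overline{\B^N/\Gamma}^{\tor}\\
@VVV@VVV\\
X@>>>\overline{\B^N/\Gamma}^{\BB}.
\end{CD}
\]

\section{Preliminaries}\label{sec:prelim}
\subsection{The Deligne-Mostow period maps}\label{subsec:DM}
We shall use the following more precise form of Theorem \ref{thm:DM}, proved in the same references. The quotient $\B^{n-3}/\Gamma_\mu$ is the space of $\mu$-stable configurations, modulo permutations of points of equal weight. The hyperplanes of the arrangement $\HH_\mu$ lie over the divisors $x_i=x_j$ with $\mu_i+\mu_j<1$. The deck group of $f_\mu$ is generated by the elements $\tau_\g^{k_{ij}}$, where $\g$ runs through the curves surrounding such a pair.

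\begin{prop}\label{prop:exist}
Ball models exist for all types listed in Theorem \ref{main:list}. For $g=0$ and $n\le8$, there is one with $H=\PMod$.
\end{prop}
\begin{proof}
If $N=1$, then $\T$ is a disc and we take $\HH=\emptyset$. All weights with entries in $\frac16\Z$ satisfy $\Sigma$INT, and they exist for $n\le12$. Weights with entries in $\frac14\Z$ exist for $n\le8$. For these, all $k_{ij}$ are even, so the deck group lies in $\PMod$. This treats genus $0$, and hence the types $(1,2)$ and $(2,0)$.

For the type $(2,1)$, take $\mu=((\frac3{10})^6,\frac15)$. Let $\HH'\subset\HH_\mu$ consist of the hyperplanes over the collisions among the first six points. Then $(\B^4\setminus\HH')/\Gamma_\mu$ parametrizes six distinct unordered points together with an arbitrary seventh point. It is therefore the coarse space of $\M_{2,1}$. The two orbifold structures agree off the divisor where the seventh point is a branch point. Both have order $2$ along this divisor, since $k_{i7}=4$. Hence they coincide.

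For the type $(1,3)$, divide $(E,p_1,p_2,p_3)$ by the involution $x\mapsto p_1+p_2-x$. This gives four branch points, the image of $p_3$, which may be a branch point, and the image of $p_1$, which differs from the other five. The same argument applies with $\mu=((\frac14)^4,\frac14,\frac34)$, where we permute only the first four points, and $H$ is the stabilizer of $p_3$.
\end{proof}

\begin{lem}\label{lem:deck}
Two period maps on $\T$ with the same deck group are equivalent.
\end{lem}
\begin{proof}
They differ by a biholomorphism $\B^N\setminus\HH\to\B^N\setminus\HH'$. This map and its inverse are bounded. By Riemann's extension theorem and the maximum principle, they extend to mutually inverse self-maps of $\B^N$.
\end{proof}

From now on we assume $2g+n\ge5$. Then $N\ge2$, and $\Mod$ acts faithfully on $\T$.

\subsection{Logarithmic projective connections}
The augmented Teichm\"uller space $\overline\T$ is a union of strata $\T_\sigma$, indexed by the multicurves $\sigma$. Each stratum is a product of Teichm\"uller spaces. For $H$ of finite index, $X=\overline\T/H$ is the normalization of $\overline\M_{g,n}/S_n$ in $\T/H$; see \cite{HV10}.

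The universal deformation of a stable curve in $\T_\sigma$ has coordinates $t_\g$ ($\g\in\sigma$) and $z_j$, where the node $\g$ persists along $t_\g=0$. Choose $m$ such that $H$ contains the $m$-th powers of all Dehn twists. Adjoining the roots $t_\g^{1/m}$ gives a polydisc, which we call a \emph{chart}. Locally, $X$ is a finite quotient of a chart. Holomorphic objects on a closed stratum $\overline\T_\sigma$ are understood in terms of charts.

The commuting vector fields $e_\g=t_\g\,\partial/\partial t_\g$ and $\partial/\partial z_j$ form the \emph{standard frame} of the logarithmic tangent bundle $\Theta$. Along $\overline\T_\sigma$, the sections $e_\g$ ($\g\in\sigma$) do not depend on the coordinates. The quotient of $\Theta|_{\overline\T_\sigma}$ by these sections is the logarithmic tangent bundle $\Theta_\sigma$ of the stratum.

\begin{lem}\label{lem:liouville}
A holomorphic function on $\overline\T_\sigma$ which is invariant under a subgroup of finite index of the stabilizer of $\sigma$ is constant. A section of $\Theta_\sigma$ with the same property is zero.
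\end{lem}
\begin{proof}
The quotient of $\overline\T_\sigma$ is compact and connected, which gives the first claim. An invariant section of $\Theta_\sigma$ is a complete vector field tangent to the boundary. Its orbits are entire curves in the bounded domain $\T_\sigma$, and hence are constant.
\end{proof}

Two torsion-free connections on $\Theta$ are \emph{projectively equivalent} if their difference has the form $(v,w)\mapsto\omega(v)w+\omega(w)v$ for a logarithmic $1$-form $\omega$. A \emph{logarithmic projective connection} on $X$ is a compatible, $H$-invariant choice of an equivalence class on every chart, represented by a connection $\nabla$ whose Christoffel symbols in the standard frame are holomorphic.

Along $\overline\T_\g$, the map $R_\g:v\mapsto\nabla_{e_\g}v$ is an endomorphism of $\Theta$. Changing the representative $\nabla$ adds $\omega(e_\g)\,\mathrm{id}+e_\g\otimes\omega$ to it. Hence the image of $R_\g e_\g$ in $\Theta_\g$ is a well-defined invariant section, and it vanishes by Lemma \ref{lem:liouville}. We write $R_\g e_\g=r_\g e_\g$, and let $\overline R_\g$ be the induced endomorphism of $\Theta_\g$. Then
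\begin{equation}\label{eq:A}
A_\g:=r_\g\,\mathrm{id}-2\overline R_\g
\end{equation}
does not depend on the representative. It is a global endomorphism of $\Theta_\g$, and its eigenvalues are constant by Lemma \ref{lem:liouville}.

\subsection{Local computations on the ball quotient}\label{subsec:local}
Fix a ball model. We replace $\Gamma$ by a torsion-free subgroup of finite index with smooth toroidal compactification, and $H$ by the preimage of this subgroup. This does not change the period map. Now $U=\T/H$ is a smooth variety with fundamental group $H$.

Near a point of $\B^N$, the arrangement is linear in affine coordinates. Near a cusp we use Siegel coordinates $(w,z)\in\C\times\C^{N-1}$. These are affine coordinates on $\P^N\supset\B^N$, and after scaling $w$, the functions $q=e^{2\pi iw}$ and $z$ are local coordinates on $\overline{\B^N/\Gamma}^{\tor}$. Since the hyperplanes have quotients of finite volume, those which meet a small horoball pass through the cusp. They are therefore given by affine equations in $z$ alone.

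It follows that blowing up the closures of the images of the flats, in order of increasing dimension, gives a smooth projective variety $Y$ in which $\partial Y=Y\setminus U$ has normal crossings. For a component $E$ of $\partial Y$, put $c_E=0$ if $E$ is a toroidal boundary divisor. Otherwise $E$ comes from a flat, and we let $c_E$ be its codimension. If $\LL$ is the automorphic $\mathbb Q$-line bundle, which is ample on $\overline{\B^N/\Gamma}^{\BB}$, then
\begin{equation}\label{eq:canonical}
K_Y+\partial Y=(N+1)\LL+\sum_Ec_EE.
\end{equation}

\begin{lem}\label{lem:morphisms}
The identity of $U$ extends to morphisms $Y\to X\to\overline{\B^N/\Gamma}^{\BB}$.
\end{lem}
\begin{proof}
Locally on $Y$, the family of pointed curves has stable reduction at the generic points of $\partial Y$ after a Kummer cover. It then extends over the whole cover \cite{Moc99}. This gives a morphism $Y\to\overline\M_{g,n}/S_n$, which lifts to $X$ by normality. For the second morphism, note that $\B^N/\Gamma$ is complete hyperbolic and has finite complement in $\overline{\B^N/\Gamma}^{\BB}$. It is thus hyperbolically imbedded, and the extension theorem for maps from complements of normal crossing divisors \cite[Section 6.3]{Kob98} applies to each chart.
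\end{proof}

Hence, for every curve $\g$, the image of $\overline\T_\g$ in $X$ is the birational image of a component $E_\g$ of $\partial Y$. We write $c_\g=c_{E_\g}$. At a general point of $t_\g=0$, the map from a chart to $Y$ is finite and ramified only along the boundary. It therefore identifies the logarithmic tangent bundles. A local equation $y$ of $E_\g$ equals $t_\g^{\lambda_\g}$ up to a unit, for some rational number $\lambda_\g>0$.

\begin{prop}\label{prop:local}
The projective structure of the ball extends to a logarithmic projective connection on $X$. If $c_\g=0$, then $A_\g=0$. Otherwise $A_\g$ has the eigenvalue $-\lambda_\g$ with multiplicity $c_\g-1$, and the eigenvalue $\lambda_\g$ with multiplicity $N-c_\g$.
\end{prop}
\begin{proof}
The projective structure is represented by the flat connection $\nabla$ of any system of affine coordinates. At a general point of a toroidal divisor, the frame $q\,\partial/\partial q$, $\partial/\partial z_j$ is parallel, so all Christoffel symbols vanish.

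Next consider a flat $x_1=\dots=x_c=0$. Coordinates at a general point of its divisor are given by $x_1=y$, $x_i=yu_i$ for $2\le i\le c$, and $x_j=u_j$ for $j>c$. With $e=y\,\partial/\partial y$, the only non-zero covariant derivatives in the frame $e,\partial/\partial u_i$ are
\[
\nabla_ee=e,\qquad \nabla_e\frac\partial{\partial u_i}=\nabla_{\partial/\partial u_i}\,e=\frac\partial{\partial u_i}\quad(2\le i\le c).
\]
Since $e_\g=\lambda_\g e$ along the divisor, (\ref{eq:A}) gives the stated eigenvalues.

On the interior of a chart, the projective class has a unique representative whose Christoffel symbols in the standard frame are trace-free. By the above, these symbols are holomorphic at the general points of the boundary. They extend to the chart by Hartogs' theorem.
\end{proof}

\begin{lem}\label{lem:meridian}
The deck group of the period map is generated by the stabilizers in $H$ of general points of the strata $\T_\g$ with $c_\g=1$.
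\end{lem}
\begin{proof}
The deck group is $\pi_1(\B^N\setminus\HH)$, which is generated by small loops around the hyperplanes. The divisor of a hyperplane in $Y$ is not contracted in $\overline{\B^N/\Gamma}^{\BB}$. By Lemma \ref{lem:morphisms} it is not contracted in $X$, so it equals some $E_\g$. A small loop around $E_\g$ generates the stabilizer of a general point of $\T_\g$, up to conjugation in $H$.
\end{proof}

\section{Exponents and the residue formula}\label{sec:exp}
In this section we fix an arbitrary logarithmic projective connection on $X$.

\subsection{Definition of the exponents}
Let $\g$ and $\d$ be distinct disjoint curves. Along $\overline\T_{\{\g,\d\}}$, the image of $A_\g e_\d$ in $\Theta_{\{\g,\d\}}$ vanishes by Lemma \ref{lem:liouville}. By the same lemma,
\[
A_\g e_\d=\theta(\g;\d)\,e_\d
\]
for a constant $\theta(\g;\d)$, which we call an \emph{exponent}. The function $\theta$ is $H$-invariant.

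\begin{lem}\label{lem:side}
The exponent $\theta(\g;\d)$ depends only on $\g$ and on the component of $S\setminus\g$ containing $\d$.
\end{lem}
\begin{proof}
Call two curves in $S\setminus\g$ \emph{neighbors} if they lie in a common four-holed sphere or one-holed torus in $S\setminus\g$. They then define two boundary points of a one-dimensional stratum $\overline\T_\sigma$ with $\g\in\sigma$. The endomorphism $A_\g$ induces a constant on the line bundle $\Theta_\sigma$, and at the boundary point $\d$ this constant is $\theta(\g;\d)$. Hence neighbors give the same exponent.

It remains to join any two curves in a component of $S\setminus\g$ by a chain of neighbors. This is trivial if the component is a four-holed sphere or a one-holed torus. Otherwise its curve complex is connected, so we may assume that the two curves are disjoint. They then bound a common pair of pants, and so lie in a five-holed sphere or a two-holed torus. In each of these surfaces, two disjoint curves have a common neighbor.
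\end{proof}

Accordingly, for a connected subsurface $W$ disjoint from $\g$, we write $\theta(\g;W)$ for the exponent given by any curve in $W$. If $\g$ is non-separating or surrounds exactly two punctures, it has only one exponent, which we denote by $\theta(\g)$. Evaluating at a zero-dimensional stratum, we see that the exponents of $\g$ are exactly the eigenvalues of $A_\g$. For a ball model and a curve with only one exponent, Proposition \ref{prop:local} therefore gives
\begin{equation}\label{eq:three}
(c_\g,\theta(\g))=(1,\lambda_\g),\quad(0,0)\quad\text{or}\quad(N,-\lambda_\g).
\end{equation}

\subsection{The residue formula}
Let $\sigma$ be a multicurve such that $S\setminus\sigma$ consists of one four-holed sphere $W$ and pairs of pants. For $\d\in\sigma$, let $b_\d\in\{0,1,2\}$ be the number of sides of $\d$ which face $W$.

\begin{prop}\label{prop:residue}
Fix $\g\in\sigma$. Put $w_\g=2\theta(\g;W)$, and $w_\d=\theta(\d;W)-\theta(\d;\g)$ for $\d\ne\g$. Then
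\[
\langle\theta(\,\cdot\,;\g)\rangle_W=1-\sum_{\d\in\sigma}b_\d w_\d.
\]
\end{prop}
\begin{proof}
We work on a finite cover $C$ of $\overline\M_{0,4}$, obtained as the quotient of $\overline\T_\sigma$ by a subgroup of finite index of the stabilizer of $\sigma$ in $H$. A standard frame consists of the $e_\d$ ($\d\in\sigma$) and one more vector $e_0$. Let $\omega_\d,\omega_0$ be the dual frame, and consider the local logarithmic $1$-form
\[
\beta=\bigl(\omega_0(\nabla_{e_0}e_0)-2\,\omega_\g(\nabla_{e_0}e_\g)\bigr)\,\omega_0
\]
on $C$. It does not depend on the representative $\nabla$. At a cusp $p$ given by a curve $\eta\subset W$, we have $e_0=e_\eta$ and $\omega_0=dt_\eta/t_\eta$. By (\ref{eq:A}), the residue of $\beta$ at $p$ is $e_p\,\theta(\eta;\g)$.

We now change coordinates. Put $\ell(\d;\cdot)=\frac12(r_\d-\theta(\d;\cdot))$. Along $C$ we have $\nabla_{e_\d}e_\d=r_\d e_\d$ and, since $\nabla$ is torsion-free,
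\[
\nabla_{e_\d}e_{\d'}=\ell(\d;\d')e_{\d'}+\ell(\d';\d)e_\d\quad(\d\ne\d'),\qquad
\omega_0(\nabla_{e_0}e_\d)=\omega_0(\nabla_{e_\d}e_0)=\ell(\d;W).
\]
Replace each $t_\d$ by $g_\d t_\d$, where $g_\d$ is a unit, and write $d\log g_\d|_C=\psi_\d\omega_0$. Then $e_0$ becomes $e_0-\sum\psi_\d e_\d$ and $\omega_\g$ becomes $\omega_\g+\psi_\g\omega_0$. Hence $\omega_0(\nabla_{e_0}e_0)$ changes by $-2\sum_\d\psi_\d\,\ell(\d;W)$, and $\omega_\g(\nabla_{e_0}e_\g)$ changes by
\[
\psi_\g\bigl(\ell(\g;W)-r_\g\bigr)-\sum_{\d\ne\g}\psi_\d\,\ell(\d;\g).
\]
Altogether, $\beta$ changes by $\sum_\d w_\d\,d\log g_\d$. If instead we replace $e_0$ by $he_0$, then $\beta$ changes by $d\log h$.

Thus $\beta$ transforms like a logarithmic connection on the formal product of $\Theta_\sigma$ with the $w_\d$-th powers of the conormal bundles of the divisors $t_\d=0$. By the residue theorem, the sum of its residues is minus the degree of this product. On $\overline\M_{0,4}$, the logarithmic tangent bundle has degree $-1$. The conormal bundle of $t_\d=0$ is the product of the two cotangent lines at the node, and so has degree $b_\d$. Dividing by the degree of $C$ gives the claim.
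\end{proof}

\begin{cor}\label{cor:relations}
Let $\d\in\sigma$ satisfy $b_\d=1$.
\begin{enumerate}
\item We have $\langle\theta(\,\cdot\,;\d)\rangle_W=1-2\theta(\d;W)$.
\item If $\g\in\sigma$ has $b_\g=0$ and bounds a common pair of pants of $S\setminus\sigma$ with $\d$, then $\theta(\d;\g)=-\theta(\d;W)$.
\end{enumerate}
\end{cor}
\begin{proof}
For every other curve $\d'\in\sigma$, the curve $\d$ and the surface $W$ lie in the same component of $S\setminus\d'$. So (1) follows from Lemma \ref{lem:side} and Proposition \ref{prop:residue}, applied to $\d$. For the same reason, the proposition applied to $\g$ reads
\[
\langle\theta(\,\cdot\,;\g)\rangle_W=1-\theta(\d;W)+\theta(\d;\g).
\]
No curve in $W$ separates $\g$ from $\d$. Hence the left-hand side is the same as in (1), and (2) follows.
\end{proof}

\begin{cor}\label{cor:hyperplanes}
For a ball model, every curve $\d$ with $c_\d=1$ is non-separating or surrounds exactly two punctures.
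\end{cor}
\begin{proof}
Otherwise $\d$ separates $S$, and both sides contain curves. As $(g,n)\ne(2,0)$, one side contains a four-holed sphere adjacent to $\d$. By Corollary \ref{cor:relations} (2), the two exponents of $\d$ are opposite. But if $c_\d=1$, they are both equal to $\lambda_\d>0$.
\end{proof}

\section{The case of five points}\label{sec:five}
In this section we prove Theorem \ref{main:five}. The Hodge index theorem will turn $\varphi$ into a first-order deformation of a unitary Gassner representation, defined on a subgroup of finite index. We then show that the deformation is again a Gassner representation.

\subsection{Review of the Gassner representation}
Let $V$ be the five-punctured sphere. By an \emph{arc} we mean an isotopy class of simple arcs joining two distinct punctures. Every curve surrounds a unique arc, and we identify curves with arcs in this way. Triangles, quadrilaterals and pentagons are embedded, have distinct punctures as vertices, and contain no puncture in their interior.

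Let $\mathbb L$ be a local system of rank one on $V$, over $\C$ or over $R=\C[\e]/(\e^2)$. Its local monodromies $\chi_1,\dots,\chi_5$ have product $1$, and we assume that all $\chi_i-1$ are units. Put $M(\mathbb L)=H_1^{\mathrm{lf}}(V,\mathbb L)$. For any triangulation with vertices at the punctures, this module has one generator for each edge and one relation for each triangle. The relation involves the three sides, with unit coefficients.

Every arc $a$ spans a submodule $[a]\subset M(\mathbb L)$. The group $\PMod_{0,5}$ acts projectively on $M(\mathbb L)$, with $h[a]=[ha]$. If $a$ joins $i$ to $j$, then with suitable orientation conventions $T_a$ acts by $\chi_i\chi_j$ on $[a]$, and trivially on the classes of arcs disjoint from $a$.

Over $\C$ we use two facts from \cite[Section 2]{DM86}.
\begin{enumerate}
\item[(A)] The three edges of a simple path through four punctures give a basis of $M(\mathbb L)$. In particular, any two sides of a triangle are independent.
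\item[(B)] If $\chi_j=e^{2\pi i\nu_j}$ with $\nu_j>0$ and $\sum\nu_j=1$, then the action preserves a definite Hermitian form.
\end{enumerate}
By (A) and the triangle relations, an endomorphism which preserves every $[a]$ is a scalar. The same holds over $R$ when $M(\mathbb L)$ is free.

\subsection{Construction of the deformation}
Let $\varphi$ be as in Theorem \ref{main:five}. We may assume that $\varphi$ is real, and that it is invariant under a normal subgroup $G\subset\PMod_{0,5}$ of index $k$. Then $T_a^k\in G$ for all $a$. Choose a prime $p>\max(k,5)$, and let $\mathbb L$ be the complex local system given by $\nu=\frac1p(1,1,1,1,p-4)$. By (B) we obtain a representation $\rho:\PMod_{0,5}\to\PU(3)$.

Each $\rho(T_a^k)$ is a complex reflection of order $p$ with root line $[a]$. Put $\mathfrak g=\mathfrak{su}(3)$. A $G$-invariant element of $\mathfrak g$ preserves every $[a]$, so $\mathfrak g^G=0$. Let $\pi_a$ be the orthogonal projection to $[a]$, and put $\xi_a=\sqrt{-1}\,(\pi_a-\frac13)\in\mathfrak g$. Disjoint arcs span orthogonal lines. For the inner product $(\xi,\xi')=-\operatorname{tr}(\xi\xi')$, we therefore have
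\begin{equation}\label{eq:xi}
(\xi_a,\xi_a)=\tfrac23,\qquad(\xi_a,\xi_b)=-\tfrac13\quad\text{if $a$ and $b$ are disjoint}.
\end{equation}

\begin{prop}\label{prop:deform}
There is a representation $\rho_\e:G\to\PGL_3(R)$ reducing to $\rho$ with the following property. For each arc $a$, joining $i$ to $j$, there is a decomposition $R^3=Rv_a\oplus P_a$, with $v_a$ reducing to a generator of $[a]$, such that $\rho_\e(T_a^k)$ acts by scalars on both summands. The ratio of these scalars is
\begin{equation}\label{eq:ratio}
(\chi_i\chi_j)^k\Bigl(1+\frac{\sqrt{-1}}p\,\varphi(a)\,\e\Bigr).
\end{equation}
\end{prop}
\begin{proof}
Put $m=kp$, and let $G'$ be the kernel of $G\to H_1(\M_{0,5},\Z/m)$. The twists about two disjoint arcs $a,b$ form part of a basis of $H_1(\M_{0,5},\Z)$. Hence $G'\cap\langle T_a,T_b\rangle=\langle T_a^m,T_b^m\rangle$. It follows that $Z=\overline\T_{0,5}/G'$ is a smooth projective surface. Its boundary has simple normal crossings, with components $D_a$ indexed by the $G'$-orbits of arcs. The loop around $D_a$ is $T_a^m$. Since $\rho(T_a^m)=1$, the local system $\mathfrak g$ extends to $Z$, and $\xi_a$ is a flat section of it along $D_a$. Consider the real class
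\[
\zeta=\sum_a\varphi(a)\,[D_a]\otimes\xi_a\in H^2(Z,\mathfrak g),
\]
which has Hodge type $(1,1)$.

Let $d_a$ be the degree of $D_a\to\overline\M_{0,4}$. Then $D_a^2=-d_a/m$, and all cusps of $D_a$ have ramification index $m$. By (\ref{eq:xi}) and the hypothesis on $\varphi$,
\[
\zeta\cdot([D_a]\otimes\xi_a)=\frac{d_a}m\Bigl(-\frac23\varphi(a)-\frac13\langle\varphi\rangle_{W_a}\Bigr)=0.
\]
Hence $\zeta\cdot\zeta=0$. The product of $\zeta$ with a $G$-invariant K\"ahler class lies in $H^4(Z,\mathfrak g)^G$, which is dual to $\mathfrak g^G=0$. So $\zeta$ is primitive. By the Hodge-Riemann relations for unitary local systems \cite[Section 2]{Zuc79}, the intersection form is negative definite on real primitive classes of type $(1,1)$. We conclude that $\zeta=0$.

The Gysin sequence
\[
H^1(G',\mathfrak g)\longrightarrow\bigoplus_aH^0(D_a,\mathfrak g)\longrightarrow H^2(Z,\mathfrak g)
\]
now gives a cocycle $\alpha$ on $G'$ with $\alpha(T_a^m)=\varphi(a)\xi_a$ for all $a$. These values are $G$-equivariant. Averaging over $G/G'$, we may assume that $\alpha$ is a cocycle on $G$. Put $\rho_\e(h)=(1+\e\alpha(h))\rho(h)$.

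By the cocycle relation, $\alpha(T_a^m)$ is $p$ times the $\rho(T_a^k)$-invariant component of $\alpha(T_a^k)$. The other components can be removed by conjugating with a matrix congruent to $1$ modulo $\e$. So $\rho_\e(T_a^k)$ is conjugate in this way to $(1+\e\varphi(a)\xi_a/p)\,\rho(T_a^k)$, which proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{main:five}}
The two scalars in Proposition \ref{prop:deform} differ by a unit, so $Rv_a$ is determined by $\rho_\e(T_a^k)$. Consequently,
\begin{equation}\label{eq:equiv}
\rho_\e(h)Rv_a=Rv_{ha}\qquad(h\in G).
\end{equation}

\emph{Step 1: triangles.} Let $a,b,c$ be the sides of a triangle, and let $a'$ be the arc disjoint from it. By (\ref{eq:equiv}), the vectors $v_a,v_b,v_c$ are eigenvectors of $\rho_\e(T_{a'}^k)$. Modulo $\e$ they are orthogonal to $[a']$, so they lie in the free module $P_{a'}$ of rank $2$. They are pairwise independent modulo $\e$ by (A). Hence they satisfy a linear relation whose three coefficients are units.

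\emph{Step 2: a local system.} Choose a simple closed path $Q$ through the five punctures. It divides the sphere into two pentagons, both of which we triangulate. The coefficients of the relations in Step 1 glue the trivial local systems on the triangles along the edges. We obtain a local system $\mathbb L_\e$ of rank one over $R$, reducing to $\mathbb L$, for which these are the defining relations of $M(\mathbb L_\e)$. So there is a homomorphism $M(\mathbb L_\e)\to R^3$ taking $[a]$ to $Rv_a$ for every edge $a$ of the triangulation. It is an isomorphism modulo $\e$, and hence an isomorphism by Nakayama's lemma. We identify the two modules, and call an arc $a$ \emph{good} if $[a]=Rv_a$.

\emph{Step 3: all arcs are good.} A diagonal of a quadrilateral forms a triangle with two of the sides, and another triangle with the other two. By (A), these two pairs of sides span direct summands of rank $2$ which are distinct modulo $\e$. Their intersection is free of rank one. By Step 1, if all four sides are good, then so are both diagonals. Using flips, we see that if a pentagon has a triangulation by good arcs, then all its diagonals are good.

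Call a simple closed path through the five punctures good if its edges and the diagonals on both of its sides are good. Thus $Q$ is good. Let $(1,2,3,4,5)$ be a good path, and apply a half twist about its edge $12$. Up to exchanging the two sides, the edges $51$ and $23$ are replaced by the inner diagonal $52$ and the outer diagonal $13$. The new inner pentagon is triangulated by the old edge $23$ and the old inner diagonal $24$. The new outer pentagon is triangulated by the old edge $51$ and the old outer diagonal $14$. So the new path is good. The half twists about the edges of $Q$ generate $\Mod_{0,5}$, and hence $hQ$ is good for every $h\in\Mod_{0,5}$. Every arc is an edge of some $hQ$.

\emph{Step 4: conclusion.} By Step 3 and (\ref{eq:equiv}), the representation $\rho_\e$ and the Gassner representation of $\mathbb L_\e$ act in the same way on all the submodules $[a]$. So they coincide on $G$. Write the local monodromies of $\mathbb L_\e$ as $\chi_i(1+y_i\e)$, where $\sum y_i=0$. Comparing the action of $T_a^k$ with (\ref{eq:ratio}), we obtain $\sqrt{-1}\,\varphi(a)=kp\,(y_i+y_j)$. \qed

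\section{Recovering the weights and proof of the main results}\label{sec:proof}
\subsection{The weights}
Cut $S$ along $g$ disjoint curves with connected complement. The result $S'$ is a sphere with $h=2g+n\ge5$ holes. Suppose that a curve $\d$ in $S'$ cuts off a set $I$ of holes with $2\le|I|\le h-3$. The other side of $\d$ in $S'$ contains curves, and we denote by $\theta_I(\d)$ the exponent which they define.

\begin{thm}\label{thm:weights}
For every logarithmic projective connection on $X$, there are numbers $\mu_1,\dots,\mu_h$ with $\sum\mu_i=2$ such that, for all $\d$ and $I$ as above,
\[
\theta_I(\d)=1-\sum_{i\in I}\mu_i.
\]
\end{thm}
\begin{proof}
Let $V\subset S'$ be a five-holed sphere. It divides the holes of $S'$ into five non-empty sets $I_1,\dots,I_5$. By Corollary \ref{cor:relations} (1), the function $\g\mapsto\theta(\g;W_\g)-\frac15$ on the curves in $V$ satisfies the hypothesis of Theorem \ref{main:five}. So there are $m_1,\dots,m_5$ with sum $2$, depending on $V$, such that
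\begin{equation}\label{eq:V}
\theta_{I_a\cup I_b}(\d)=1-m_a-m_b\quad\text{for every curve $\d\subset V$ cutting off $I_a\cup I_b$}.
\end{equation}

We first show that $\theta_I(\d)$ depends only on $I$. Regard the holes as points in convex position in the plane, with $I$ consecutive and $\d$ surrounding its convex hull. The group $\PMod_{0,h}$ is generated by the twists $T_{ij}$ about the curves surrounding the segments $[i,j]$. Such a twist fixes $\d$ unless, say, $i\in I$ and $j\notin I$. In that case $\d$ and $T_{ij}^{\pm1}\d$ lie in a four-holed sphere with the sets $\{i\}$, $I\setminus\{i\}$, $\{j\}$ and the rest. The last set has at least two elements, so this sphere lies in a five-holed one. Applying (\ref{eq:V}) to all translates of the latter gives
\[
\theta_I(\phi T_{ij}^{\pm1}\d)=\theta_I(\phi\d)\qquad(\phi\in\PMod_{0,h}).
\]
Hence $\theta_I$ is constant on the orbit of $\d$, which consists of all curves cutting off $I$.

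Put $u(I)=1-\theta_I$. By (\ref{eq:V}), we have $u(ij)+u(kl)=u(ik)+u(jl)$ for distinct holes $i,j,k,l$. Thus $\mu_i=\frac12(u(ij)+u(ik)-u(jk))$ is independent of $j$ and $k$, and $u(ij)=\mu_i+\mu_j$. Moreover, (\ref{eq:V}) gives
\begin{equation}\label{eq:lantern}
u(I_1\cup I_2)+u(I_1\cup I_3)+u(I_2\cup I_3)+2u(I_4\cup I_5)=4
\end{equation}
for every partition into five non-empty sets. If $3\le|I|\le h-3$, then $u(I)+u(I^c)=2$ by Corollary \ref{cor:relations} (2). Writing $I=I_1\cup I_2\cup I_3$, we obtain
\[
2u(I)=u(I_1\cup I_2)+u(I_1\cup I_3)+u(I_2\cup I_3).
\]
By induction $u(I)=\sum_{i\in I}\mu_i$, and then (\ref{eq:lantern}) says that $\sum\mu_i=2$.
\end{proof}

We now return to a ball model, with the notation of Subsection \ref{subsec:local}. The exponents are then rational, and the positivity of $\LL$ gives an inequality among them.

\begin{lem}\label{lem:positive}
Let $g\le1$. Assume that the exponent of a curve surrounding two punctures $i,j$ depends only on the pair, and denote it by $\theta_{ij}$. Then, for every $i$,
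\[
\sum_{j\ne i}\bigl(\theta_{ij}+(N+1)\max(0,-\theta_{ij})\bigr)<2g-3+n.
\]
\end{lem}
\begin{proof}
Let $F$ be a general fiber of the map $\overline\M_{g,n}\to\overline\M_{g,n-1}$ which forgets the point $i$. The log canonical bundle has degree $2g-3+n$ on $F$. The curve $F$ meets the boundary transversally in $n-1$ points, one for each $j\ne i$, and these are general points of their divisors. A connected cover $F'\to F$, of some degree $d$, maps to $Y$, and along it the log canonical bundles of $Y$ and of $\overline\M_{g,n}$ agree. If a point of $F'$ has ramification index $e$ and maps to $E_\g$, its intersection multiplicity with $E_\g$ is $e\lambda_\g$. By (\ref{eq:three}), we have $c_\g\lambda_\g=\theta(\g)+(N+1)\max(0,-\theta(\g))$. So (\ref{eq:canonical}) shows that the difference of the two sides of the inequality is $(N+1)\,\LL\cdot F'/d$, which is positive.
\end{proof}

\subsection{Genus zero}
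\begin{thm}\label{thm:zero}
The period map of a ball model of type $(0,n)$, $n\ge5$, is equivalent to $f_\mu$ for some $\mu$ satisfying $\Sigma\mathrm{INT}$, and $H\subset H_\mu$. Moreover $n\le12$, with equality only for $\mu=(\frac16)^{12}$. If $H\subset\PMod$, then $n\le8$.
\end{thm}
\begin{proof}
Let $\mu$ be given by Theorem \ref{thm:weights}. The exponents are invariant under the original group $H$, so $H$ preserves $\mu$. We have $\theta_{ij}=1-\mu_i-\mu_j$ and $\sum_{j\ne i}\theta_{ij}=n-3-(n-2)\mu_i$. As $N+1=n-2$, Lemma \ref{lem:positive} becomes
\[
\mu_i>\sum_{j\ne i}\max(0,\mu_i+\mu_j-1).
\]
It follows that all weights lie strictly between $0$ and $1$.

By Corollary \ref{cor:hyperplanes} and (\ref{eq:three}), we have $c_\g=1$ if and only if $\g$ surrounds a pair $i,j$ with $\mu_i+\mu_j<1$. In this case $\lambda_\g=1-\mu_i-\mu_j$. The stabilizer in $\Mod$ of a general point of $\T_\g$ is generated by $\tau_\g$, which rotates $t_\g$ by $\pi$. The stabilizer in $H$ is thus generated by some $\tau_\g^k$, and $t_\g^{2/k}$ is a local equation of $E_\g$. Hence $k=k_{ij}$. If $k$ is odd, then $\tau_\g^k\in H$ exchanges $i$ and $j$, so $\mu_i=\mu_j$. This proves $\Sigma$INT.

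By Lemma \ref{lem:meridian} and Subsection \ref{subsec:DM}, the period map has the same deck group as $f_\mu$. By Lemma \ref{lem:deck}, the two maps are equivalent.

Finally, let $\mu_1,\mu_2$ be the two smallest weights. Then $0<\mu_1+\mu_2\le4/n<1$, so $k_{12}\ge3$ and $\mu_1+\mu_2\ge\frac13$. Hence $n\le12$, and equality forces all weights to be $\frac16$. If $H\subset\PMod$, then $k_{12}$ is even. In that case $\mu_1+\mu_2\ge\frac12$ and $n\le8$.
\end{proof}

\subsection{Positive genus}
\begin{thm}\label{thm:positive}
There is no ball model with $g\ge1$ and $2g+n\ge6$.
\end{thm}
\begin{proof}
Let $\d$ be a non-separating curve. All such curves are equivalent under $\Mod$, so we can choose $S'$ such that $\d\subset S'$ has at least three holes on each side. By Theorem \ref{thm:weights}, the exponents defined by the two sides are opposite. By Lemma \ref{lem:side}, they are equal. Hence $\theta(\d)=0$ for every non-separating curve.

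Now take any $S'$, with weights $\mu$. A curve surrounding two holes is non-separating in $S$, unless both holes are punctures of $S$ or they come from the same cut. For all other pairs of holes, the sum of the two weights is therefore $1$.

Let $g\ge2$, and choose holes $a,b$ coming from two different cuts. There is a hole $c$ coming from neither of these cuts, and the three equations for $a,b,c$ give $\mu_a=\mu_b=\mu_c=\frac12$. Varying the choices, we find that all weights are $\frac12$. This contradicts $\sum\mu_i=2$, since $h\ge6$.

Let $g=1$. Then all $n\ge4$ punctures have a common weight $x$, and both sides of the cut have weight $1-x$. The sum of the weights is $2+(n-2)x$, so $x=0$. Every curve surrounding two punctures lies in some $S'$, and hence has exponent $1$. Lemma \ref{lem:positive} now gives $n-1<n-1$, a contradiction.
\end{proof}

\begin{prop}\label{prop:sporadic}
Up to equivalence, there is exactly one period map of type $(2,1)$, and there are at most five of type $(1,3)$.
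\end{prop}
\begin{proof}
In both cases $S'$ has five holes. Let $\g$ be one of the cuts, $a$ one of its two holes, and $i$ a puncture of $S$. Let $\d\subset S'$ be a curve surrounding $a$ and $i$. Both $\g$ and $\d$ have exactly one side on the four-holed sphere $W_\d$, and no curve in $W_\d$ separates them. Corollary \ref{cor:relations} (1), applied to each of them, gives
\begin{equation}\label{eq:cut}
\theta(\g)=\theta(\d)=1-\mu_a-\mu_i.
\end{equation}
In particular, the two holes of a cut have the same weight. We also note that, for non-separating $\g$, the stabilizer in $\Mod$ of a general point of $\T_\g$ is generated by $T_\g$.

For the type $(2,1)$, let $\g,\g'$ be the cuts, and let $\g''$ surround one hole $a$ of $\g$ and one hole $a'$ of $\g'$. From $2\mu_a+2\mu_{a'}+\mu_i=2$ we get $\theta(\g'')=\mu_i/2$. Together with (\ref{eq:cut}), this gives
\[
\theta(\g)+\theta(\g')+3\theta(\g'')=1.
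\]
The three curves bound a pair of pants and play symmetric roles. Hence every non-separating curve has exponent $\frac15$. By Lemma \ref{lem:meridian} and Corollary \ref{cor:hyperplanes}, the deck group is generated by the fifth powers of the non-separating twists. Uniqueness follows from Lemma \ref{lem:deck}, and existence from Proposition \ref{prop:exist}.

For the type $(1,3)$, equation (\ref{eq:cut}) shows that each puncture has weight $2\theta(\g)$. So a curve which surrounds two punctures and is disjoint from $\g$ has exponent $1-4\theta(\g)$. Two curves which meet once are both disjoint from such a curve, and any two non-separating curves are joined by a chain in which consecutive curves meet once. Hence $\theta(\g)=\theta$ is the same for all non-separating $\g$. Lemma \ref{lem:positive} gives $0<\theta<\frac13$, so $\theta=1/k$ for an integer $k\ge4$. As in the proof of Theorem \ref{thm:zero}, the exponent $1-4/k$ is zero or of the form $2/k'$ with $k'\in\Z$. Thus $k\in\{4,5,6,8,12\}$, and $k$ determines the deck group.
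\end{proof}

This completes the proof of Theorems \ref{main:list} and \ref{main:maps}.

\subsection{Two applications}
\begin{proof}[Proof of Corollary \ref{cor:nine}]
The first two claims follow from Theorems \ref{main:list} and \ref{thm:zero}. If $N\ge4$, the type is $(0,n)$ with $n\ge7$, or it is $(2,1)$. By Theorem \ref{main:maps} and the proof of Proposition \ref{prop:exist}, the lattice $\Gamma$ is then commensurable, up to conjugation, with a lattice $\Gamma_\mu$ for at least seven weights satisfying $\Sigma$INT. All of these are arithmetic; see \cite{Mos86} and \cite[Appendix]{Thu98}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ordered}]
Suppose that such an isomorphism exists. The quotient is smooth, and the quotient map from $\B^{n-3}\setminus\HH$ is unramified in codimension one. By purity of the branch locus, $\Gamma$ acts freely on $\B^{n-3}\setminus\HH$. So we have a ball model with $H=\PMod$, and Theorem \ref{thm:zero} gives $n\le8$. Conversely, for $n\le8$, Proposition \ref{prop:exist} gives a ball model with $H=\PMod$. Since $\PMod$ acts freely on $\T_{0,n}$, its arrangement contains all mirrors.
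\end{proof}

Our argument uses the projective structure of the ball, and so does not apply to other symmetric domains. We end with the corresponding problem.

\begin{que}
For which $(g,n)$ is some $\T_{g,n}/H$ the complement of a Heegner divisor in a quotient of an irreducible domain of type IV?
\end{que}

\end{document}
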